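\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
{\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}}
{\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dv}{div}

\title{Ergodic Gibbs measures for ice in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
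The ice model is a random orientation of a periodic graph in which every vertex has as many incoming as outgoing arrows. We classify its ergodic Gibbs measures whose flux lies in the interior of the polytope of possible fluxes. For each such flux there is exactly one measure, it is tail trivial, and it gives the local statistics in large boxes with the corresponding boundary conditions. In addition, the entropy is a strictly concave function of the flux. These results hold on every connected $\Z^d$-periodic graph with even degrees and $d \geq 2$, and in particular for cubic ice, hexagonal ice and spin ice. They allow arbitrary periodic fields, as well as six-vertex weights that form an acute triangle. The proof uses neither height functions nor exact solvability.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}\label{S1}

Section \ref{S11} describes the question we study and what is known about it. The definitions and theorems are in Section \ref{S12}.

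\subsection{Preface}\label{S11}
Pauling \cite{Pau} explained the residual entropy of ice by placing an arrow on each hydrogen bond, with two arrows entering and two leaving each oxygen atom. The underlying graph is the diamond lattice for cubic ice and the wurtzite lattice for hexagonal ice. The model on the diamond lattice also describes the ground states of spin ice \cite{CMS}. Its planar analogue was solved by Lieb \cite{Lieb} and grew into the theory of the six-vertex model. The three-dimensional model has no known solution, and our picture of it comes mostly from series expansions \cite{Nag}, effective field theory \cite{Hen} and simulations, such as the recent ones in \cite{Can}.

The ice rule is a conservation law, so a translation invariant state has a mean flux (the polarization of ice, or the magnetization of spin ice). The field theory assumes that the flux is the only macroscopic parameter of the system. Mathematically, one asks whether {\em each non-extremal flux carries exactly one ergodic Gibbs measure}. Existence rules out a coexistence region in the space of fluxes, while uniqueness rules out hidden order.

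In the plane the flux is the slope of a height function, and questions of this type are well understood. Sheffield \cite{She} classified the ergodic Gibbs measures for a large class of two-dimensional random surfaces, which contains square ice. Kenyon, Okounkov and Sheffield \cite{KOS} described them for periodic planar bipartite dimers. Lammers and Tassy \cite{LT} proved strict concavity of the entropy for monotone random surfaces, including the six-vertex model with $c \geq \max(a,b)$. These works rely on the order structure of height functions, which has no counterpart for flows in dimension three.

The closest earlier work is that of Chandgotia, Sheffield and Wolfram \cite{CSW} on uniform dimer covers of $\Z^3$. They prove a patching theorem, strict concavity of the entropy, the existence of an ergodic Gibbs measure of each flux and a large deviation principle, but not uniqueness. Kenyon and Wolfram \cite{KW} treat general lattices for a dimer model whose vertex multiplicity tends to infinity. To our knowledge, the question above has remained open for three-dimensional ice. In this paper we answer it affirmatively, for all periodic lattices at once.

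\subsection{Problem statement and main results}\label{S12}
Fix $d \geq 2$. Let $G = (V,E)$ be a connected graph, with no self-loops and with all degrees even, on which $\Z^d$ acts freely with finitely many orbits of vertices and edges. Translation by $z \in \Z^d$ of a vertex, edge, configuration or event is denoted by $+z$. We fix a map $p: V \to \Z^d$ with $p(v+z) = p(v) + z$, and a translation invariant reference direction $e^- \to e^+$ on the edges. Put
$$\vec e = p(e^+) - p(e^-), \qquad E_0 = \{e : p(e^-) = 0\}, \qquad \Lambda_r = \{v : \|p(v)\|_\infty \leq r\}.$$
For $\Lambda \subset V$ we let $E(\Lambda)$ be the set of edges with at least one endpoint in $\Lambda$, and call an edge {\em interior} to $\Lambda$ if both of its endpoints are in $\Lambda$.

A {\em flow} is a function $\phi: E \to \R$ such that $\dv \phi(v) := \sum_{e^- = v} \phi_e - \sum_{e^+ = v}\phi_e$ vanishes for all $v$. An {\em ice configuration} is a flow with values in $\{\pm 1\}$, viewed as a choice of arrows. We write $\Omega$ for the set of ice configurations. A {\em local state} at $v$ is a choice of arrows on the edges at $v$, half of which are incoming. Each local state $\sigma$ is given a weight $w_v(\sigma) > 0$, in a translation invariant way. The main example is $w_v \equiv 1$, and in general we assume the following.

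\begin{definition}\label{DefW}
The weights are {\em strictly windable} if there are translation invariant numbers $q_v(m,\pi) > 0$, indexed by the averages $m$ of two local states at $v$ and the partitions $\pi$ of the edges $\{e: m_e = 0\}$ into pairs, such that for all local states $\sigma, \sigma'$
\begin{equation}\label{EqW}
w_v(\sigma) w_v(\sigma') = \sum_{\pi} q_v\Big( \frac{\sigma + \sigma'}{2}, \pi \Big).
\end{equation}
The sum is over those $\pi$ in which each pair has one incoming and one outgoing arrow of $\sigma$.
\end{definition}

This is a strict version of a condition of McQuillan \cite{McQ}, and pairings of this kind were used for Eulerian orientations in \cite{MW}. If $w_v \equiv 1$ we may take $q_v = 1/k!$, where $k$ is the number of pairs. Multiplying $w_v(\sigma)$ by $\exp(\sum_e h_e \sigma_e)$ multiplies $q_v$ by $\exp(2\sum_e h_e m_e)$, so arbitrary periodic fields are allowed. At a vertex of degree four with the usual arrow-reversal invariant weights $a,b,c$, the only constraint comes from $\sigma' = -\sigma$. There (\ref{EqW}) is solved by $(b^2 + c^2 - a^2)/2$ and its cyclic permutations, cf. \cite{CLL}. Thus the condition holds if $a,b,c$ are the sides of an acute triangle.

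For a finite $\Lambda \subset V$ and $\xi \in \Omega$, let $\PP_\Lambda^\xi$ be the probability measure on the ice configurations that agree with $\xi$ on all edges not interior to $\Lambda$, given by
$$\PP^\xi_\Lambda(\omega) = \frac{W_\Lambda(\omega)}{Z_\Lambda^\xi}, \qquad W_\Lambda(\omega) = \prod_{v \in \Lambda} w_v(\omega).$$
A probability measure $\mu$ on $\Omega$ is a {\em Gibbs measure} if $\mu = \int \PP_\Lambda^\xi \, \mu(d\xi)$ for all finite $\Lambda$.

The {\em flux} of a translation invariant flow $\phi$ is $\sum_{e \in E_0} \phi_e \vec e$, and the flux of a translation invariant measure $\mu$ is that of the flow $e \mapsto \int \omega_e \, d\mu$. Let $\cN$ be the set of fluxes of translation invariant flows with $|\phi| \leq 1$. It is a centrally symmetric polytope. Its interior $\cN^\circ$ is non-empty, since the sum of all translates of a path from $v$ to $v+z$ has flux $z$. As all degrees are even, the extreme points of the above set of flows are ice configurations, so every point of $\cN$ is the flux of some measure. For translation invariant $\mu$ and $u \in \cN$ we define the (weighted) {\em entropy}
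$$s(\mu) = \lim_{n \to \infty} \frac{H_n(\mu) + \int \log W_{\Lambda_n} \, d\mu}{(2n+1)^d}, \qquad s(u) = \max\{ s(\mu) : \mu \mbox{ has flux } u\},$$
where $H_n(\mu)$ is the Shannon entropy of the arrows on $E(\Lambda_n)$. The function $s$ is concave on $\cN$, and $-s$ is the surface tension. Our main result is as follows.

\begin{theorem}\label{T1}
Suppose that the weights are strictly windable. For every $u \in \cN^\circ$ there is exactly one translation invariant ergodic Gibbs measure $\mu_u$ of flux $u$. This measure is tail trivial, and it is the only translation invariant measure of flux $u$ and entropy $s(u)$. The function $s$ is strictly concave on $\cN^\circ$.
\end{theorem}

We say that a uniformly bounded sequence of flows $\phi^n$ has {\em asymptotic flux} $u$ if
\begin{equation}\label{EqFlux}
\lim_{n \to \infty} \frac{1}{n^d} \sum_{e \in E} f\big(p(e^-)/n\big) \, \phi^n_e \, \vec e = u \int_{\R^d} f(x)\, dx
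\end{equation}
for all continuous compactly supported $f$. A single flow is regarded as a constant sequence. By the ergodic theorem, a sample from an ergodic measure of flux $u$ almost surely has asymptotic flux $u$. The next theorem says that the microscopic details of a boundary condition are forgotten.

\begin{theorem}\label{T2}
Suppose that the weights are strictly windable and that $\xi^n \in \Omega$ has asymptotic flux $u \in \cN^\circ$. For every function $f$ of finitely many arrows and every $\epsilon > 0$ there is $c > 0$, such that for all large $n$
$$\PP_{\Lambda_n}^{\xi^n} \bigg( \Big| \frac{1}{(2n+1)^d} \sum_{\|z\|_\infty \leq n} f(\omega + z) - \int f \, d\mu_u \Big| > \epsilon \bigg) \leq e^{-cn^d}.$$
\end{theorem}

\begin{remark}
Theorem \ref{T1} may be applied to any finite index subgroup of $\Z^d$, under which $\mu_u$ remains ergodic. Hence at a flux in $\cN^\circ$ there is no spontaneous enlargement of the unit cell. Also, $\mu_u$ inherits every lattice symmetry of the model that fixes $u$.
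\end{remark}

\begin{remark}
The theorem fails on the boundary of $\cN$. On a facet for the diamond lattice, one of the four families of parallel bonds is frozen and the system splits into honeycomb dimer models. One obtains many ergodic Gibbs measures of the same flux by giving these layers i.i.d. slopes with a fixed mean. Some condition on the weights is needed as well: on $\Z^2$ existence fails in the ferroelectric phase \cite{Agg}, and translation symmetry is broken in the antiferroelectric phase \cite{GP}. We do not claim that Definition \ref{DefW} is the optimal condition. Our results do not cover dimers, and give no rate for the decay of correlations.
\end{remark}

Let us explain how the proof works. Two ice configurations differ along a family of loops and bi-infinite paths, which we call strands. If both configurations come from measures of maximal entropy, then reversing infinite strands at random keeps the entropy maximal, and so preserves the Gibbs property. This is the cluster swapping principle of \cite{She}, in the form called chain swapping in \cite{CSW}. The two measures coincide if no local statistic can tell the two directions of an infinite strand apart, and we prove this in two different ways.

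If there are several infinite strands, an augmenting path argument makes two of them meet at a vertex. There the four ends can be matched in three ways, which is incompatible with an intrinsic direction. This step is in the spirit of the indistinguishability theorem of Lyons and Schramm \cite{LS}. If there is one infinite strand, its ends cannot be rematched. We then use four configurations: we reverse a long piece of the strand from $x$ to $y$ in one pair, and from $y$ to $x$ in another. The resulting defects cancel across the pairs by a switching inequality, of the kind known for the Ising model \cite{GHS, Aiz}. This bounds one measure by a constant multiple of the other.

\subsection{Outline}
Section \ref{S2} contains deterministic facts about flows with flux in $\cN^\circ$. In Section \ref{S3} we introduce double configurations and their strands. The two cases described above are treated in Sections \ref{S4} and \ref{S5}, and Theorems \ref{T1} and \ref{T2} are proved in Section \ref{S6}.

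\section{Flows of non-extremal flux}\label{S2}

Here we show that a configuration with flux in $\cN^\circ$ can be modified freely, both on finite sets and on macroscopic boxes. The weights play no role.

\subsection{Robust flows and patching}\label{S21}
For $S \subset V$ let $\partial S$ be the set of edges with exactly one endpoint in $S$. We write $\nabla f(e) = f(e^+) - f(e^-)$ and $\langle \phi, \psi \rangle = \sum_e \phi_e \psi_e$. Then $\phi_e \nabla \one_S(e)$ is the amount that $\phi$ carries into $S$ along $e$, and $\langle \phi, \nabla f \rangle = - \sum_v f(v) \dv \phi(v)$ for finitely supported $f$.

Vertices with equal or adjacent images under $p$ are joined by paths of bounded length. Consequently, $G$ inherits the following standard properties of $\Z^d$, $d \geq 2$.
\begin{enumerate}
\item[(I1)] If $\partial S$ is finite, then $S$ or $V \setminus S$ is finite. In particular, $\langle \phi, \nabla \one_S \rangle = 0$ for all flows $\phi$.
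\item[(I2)] If $S$ is finite, then $|S|^{1 - 1/d} \leq C |\partial S|$.
\item[(I3)] If $K$ is the preimage under $p$ of a box with sides at most $r$, where $r \geq 1$, then the smaller of $|K \cap S|$ and $|K \setminus S|$ is at most $Cr$ times the number of edges of $\partial S$ within distance $C$ of $K$.
\end{enumerate}
A {\em finite modification} of an object is one of the same type that differs from it at finitely many places.

\begin{definition}
A flow $\phi$ with $|\phi| \leq 1$ is {\em robust} if $\partial S$ is finite for every $S \subset V$ such that $\phi_e \nabla \one_S(e) = 1$ for all but finitely many $e \in \partial S$.
\end{definition}
Finite modifications of robust flows are robust. We will need three lemmas, which are proved in Section \ref{S22}. The third is an analogue of the patching theorem in \cite{CSW}, and as in that paper its proof combines a cut criterion with isoperimetry.

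\begin{lemma}\label{LRobust}
A flow with $|\phi| \leq 1$ and asymptotic flux in $\cN^\circ$ is robust.
\end{lemma}

\begin{lemma}\label{LSupport}
Let $\omega, \eta \in \Omega$ with $\omega$ robust, and let $F \subset E$ be finite. Then some finite modification of $\omega$ agrees with $\eta$ on $F$.
\end{lemma}

\begin{lemma}\label{LPatch}
Suppose that $\xi^n, \eta^n \in \Omega$ both have asymptotic flux $u \in \cN^\circ$, and fix $\delta \in (0,1)$. For all large $n$ there is an ice configuration that agrees with $\eta^n$ on $E(\Lambda_{(1-\delta)n})$, and with $\xi^n$ on the edges not interior to $\Lambda_n$.
\end{lemma}

\subsection{Proof of Lemmas \ref{LRobust}, \ref{LSupport} and \ref{LPatch}}\label{S22}
For $u \in \cN^\circ$ we fix $\varrho > 0$ with $u/(1-\varrho) \in \cN$, and a translation invariant flow $\phi^u$ of flux $u$ with $|\phi^u| \leq 1 - \varrho$. For $\chi: \R^d \to \R$ we put $\chi_n(v) = \chi(p(v)/n)$ and $(\chi_n \psi)_e = \chi_n(e^-)\psi_e$. We start with an estimate for truncated flows.

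\begin{lemma}\label{LCut}
Let $\psi^n$ have asymptotic flux $0$, and let $\chi$ be smooth with compact support in $(-2,2)^d$. There is a sequence $\epsilon_n \to 0$ such that for all large $n$ and all $S \subset V$
$$|\langle \chi_n \psi^n, \nabla \one_S \rangle| \leq \epsilon_n \, |\partial S \cap E(\Lambda_{3n})|.$$
\end{lemma}
\begin{proof}
Put $P = |\partial S \cap E(\Lambda_{3n})|$. Both sides are unchanged if we replace $S$ by its complement, so by (I3) we may assume that $|S \cap \Lambda_{2n}| \leq CnP$. From $\langle \psi^n, \nabla(\chi_n \one_S) \rangle = 0$ we get
\begin{equation}\label{EqCut}
\langle \chi_n \psi^n, \nabla \one_S \rangle = - \sum_{e :\, e^+ \in S \cap \Lambda_{2n}} \psi^n_e \, \nabla \chi_n(e).
\end{equation}
Fix $k$ and divide $\Lambda_{2n}$ into $k^d$ boxes with sides $4n/k + O(1)$. Let $S'$ be the union of the boxes in which at least half of the vertices belong to $S$. By (I3), $S'$ and $S \cap \Lambda_{2n}$ differ in at most $CnP/k$ vertices. As $|\nabla \chi_n| \leq C/n$, replacing $S$ by $S'$ changes the right side of (\ref{EqCut}) by at most $CP/k$.

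The set $S'$ consists of at most $Ck^d n^{1-d}P$ boxes. Each contributes $o(n^{d-1})$, because $\nabla \chi_n(e) = n^{-1} \vec e \cdot (\operatorname{grad} \chi)(p(e^-)/n) + O(n^{-2})$ and (\ref{EqFlux}) extends to Riemann integrable $f$. Thus (\ref{EqCut}) is at most $(C/k + o(1))P$ in absolute value, uniformly in $S$. Since $k$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LRobust}]
Let $u$ be the asymptotic flux of $\phi$, and suppose $\phi_e \nabla \one_S(e) = 1$ for all but finitely many $e \in \partial S$. On these edges $(\phi - \phi^u)_e \nabla \one_S(e) \geq \varrho$. Put $P(n) = |\partial S \cap E(\Lambda_n)|$. We apply Lemma \ref{LCut} to $\phi - \phi^u$, with $0 \leq \chi \leq 1$ and $\chi = 1$ on $[-3/2,3/2]^d$, and obtain
$$\varrho P(n) \leq C_S + \epsilon_n P(3n),$$
where $C_S$ does not depend on $n$. If $P(n) \to \infty$, then $P(3n)/P(n) \to \infty$, contradicting $P(n) = O(n^d)$.
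\end{proof}

\begin{proof}[Proof of Lemma \ref{LSupport}]
Choose a finite modification $\omega'$ of $\omega$ for which $F' = \{e \in F: \omega'_e = \eta_e\}$ is as large as possible, and suppose $e \in F \setminus F'$. Let $R$ be the set of vertices that can be reached from the head of the arrow $\omega'_e$ by following arrows of $\omega'$ outside $F'$. If $R$ contains the tail of this arrow, then $e$ lies on a directed cycle avoiding $F'$, and reversing the cycle enlarges $F'$.

Otherwise $e \in \partial R$, and all arrows of $\omega'$ on $\partial R \setminus F'$ point into $R$. By robustness $\partial R$ is finite, so $\langle \omega' - \eta, \nabla \one_R \rangle = 0$ by (I1). This is impossible, as all terms of this sum are non-negative and the one indexed by $e$ is positive.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LPatch}]
Constants may depend on $u$ and $\delta$, and $n$ is large. Let $U = \Lambda_n \setminus \Lambda_{(1-\delta)n}$ and let $A$ be the set of edges interior to $U$. We are given values $\kappa_e$ for $e \notin A$. It suffices to extend them to a flow with $|\kappa| \leq 1$. Indeed, as degrees are even, no vertex meets exactly one edge with $|\kappa_e| < 1$. So if such edges exist they contain a cycle, and therefore an extreme point of the set of extensions is an ice configuration.

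The given values carry a net amount zero into $U$, because $\xi^n$ and $\eta^n$ are flows. By the max-flow min-cut theorem, if there is no extension then some $S \subset U$ satisfies $\sum_{e \notin A} \kappa_e \nabla \one_S(e) > |\partial S \cap A|$. It follows that for {\em every} extension $\kappa: E \to [-1,1]$ of the given values, which need not be a flow, and every $B \subset A$ on which $\kappa = \phi^u$,
\begin{equation}\label{EqBad}
\varrho \, |\partial S \cap B| < \langle \kappa, \nabla \one_S \rangle = -\sum_{v \in S} \dv \kappa(v) = \sum_{v \notin S} \dv \kappa(v).
\end{equation}
The last equality holds because $\kappa - \xi^n$ has finite support. We use (\ref{EqBad}) three times.

First take $B = A$. Then $\dv \kappa$ is supported on $O(n^{d-1})$ vertices, and we conclude that $|\partial S| \leq Cn^{d-1}$.

Next let $\ell = \max_e \|\vec e\|_\infty$ and $U_r = \{v : |\, \|p(v)\|_\infty - (1 - \delta/2)n| \leq r\}$, for $\ell \leq r \leq \delta n/6$. Take $B = E(U_r)$, and let $\kappa$ be $\eta^n$ on the remaining edges inside this shell and $\xi^n$ on those outside. Then $\dv \kappa$ is supported on $U_{r + \ell} \setminus U_r$. With $V_r = |S \cap U_r|$, (\ref{EqBad}) gives $|\partial S \cap E(U_r)| < C(V_{r+\ell} - V_r)$. Applying (I2) to $S \cap U_r$ we obtain
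$$V_{r + \ell} - V_r \geq c \max(1, V_r)^{1 - 1/d},$$
and so $V_{\delta n/8} \geq cn^d$. By the last equality in (\ref{EqBad}), the same bound holds for the complement of $S$. Since $d \geq 2$, the shell $U_{\delta n/8}$ is covered by a chain of boundedly many boxes of side $\delta n/100$ inside $U_{\delta n/7}$, with consecutive boxes sharing at least $cn^d$ vertices. One of these boxes must contain at least $cn^d$ vertices of both $S$ and its complement. Now (I3) gives
\begin{equation}\label{EqLower}
|\partial S \cap E(U_{\delta n/6})| \geq cn^{d-1}.
\end{equation}

Finally, choose smooth $\chi, \chi' : \R^d \to [0,1]$ as follows. The function $\chi$ equals $1$ for $\|x\|_\infty \leq 1 - \delta/4$ and is supported in $\|x\|_\infty < 1$, while $\chi'$ equals $1$ for $\|x\|_\infty \leq 1 - 7\delta/8$ and is supported in $\|x\|_\infty < 1 - 3\delta/4$. Take
$$\kappa = \xi^n + \chi_n (\phi^u - \xi^n) + \chi'_n (\eta^n - \phi^u), \qquad B = E(U_{\delta n/6}).$$
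By Lemma \ref{LCut} and $|\partial S| \leq Cn^{d-1}$ we have $\langle \kappa, \nabla \one_S \rangle = o(n^{d-1})$. Hence (\ref{EqBad}) contradicts (\ref{EqLower}).
\end{proof}

\section{Gibbs measures on double configurations}\label{S3}

In this section we set up the comparison of two measures of maximal entropy. The main point is that the directions of infinite strands can be randomized without losing the Gibbs property.

\subsection{Equilibrium measures and strands}\label{S31}
Let $\FF_n$ be the free boundary measure on $\Lambda_n$. It gives probability $W_{\Lambda_n}/Z_n$ to each choice of arrows on $E(\Lambda_n)$ that satisfies the ice rule in $\Lambda_n$. We write $\cH_n(\nu)$ for the relative entropy of the restriction of $\nu$ to $E(\Lambda_n)$ with respect to $\FF_n$. An {\em equilibrium measure} is one that maximizes $s(\mu)$ among all translation invariant measures on $\Omega$. We use the following standard facts, see \cite[Chapter 3]{Rue}.
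\begin{enumerate}
\item[(E1)] The functional $s(\mu)$ is upper semicontinuous, and it is the average of its values on the ergodic components of $\mu$. Its maximum is $\lim_n (2n+1)^{-d} \log Z_n$. Thus a translation invariant $\mu$ is an equilibrium measure if and only if $\cH_n(\mu) = o(n^d)$.
\item[(E2)] If $\cH_n(\nu_n) = o(n^d)$ along a subsequence, then along it every limit point of the measures $(2n+1)^{-d} \sum_{\|z\|_\infty \leq n} (\nu_n + z)$ is an equilibrium measure. This follows from (E1) and the subadditivity of entropy.
\end{enumerate}

\begin{definition}
A {\em skeleton} is a pair $\zeta = (m, \pi)$, where $m$ is a flow with values in $\{0, \pm 1\}$, and for each $v$, $\pi_v$ is a partition into pairs of the {\em zero edges} $\{e : m_e = 0\}$ at $v$. The pairings divide the zero edges into trails, called {\em strands}. A strand is either a finite {\em loop}, or is bi-infinite and has two {\em ends}. A {\em double configuration} is a skeleton with a direction on each strand.
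\end{definition}

Equivalently, a double configuration is a triple $(\omega, \omega', \pi)$ with $\omega, \omega' \in \Omega$ and $m = (\omega + \omega')/2$, in which $\omega$ follows the directions of the strands and $\omega'$ opposes them. A skeleton and its finite modifications have the same set of ends, although the strands may match these ends differently.

We give a double configuration the weight $q_v(m, \pi_v)$ at $v$, which does not depend on the directions of the strands. The variables {\em interior} to $\Lambda$ are the two arrows on each interior edge and the pairings at the vertices of $\Lambda$. With these conventions, $\PP_\Lambda^\eta$, Gibbs measures, $\FF_n$ and $\cH_n$ are defined for double configurations as before. For measures $\alpha, \alpha'$ on $\Omega$, we let $\alpha \otimes \alpha'$ be the law of the double configuration in which $\omega \sim \alpha$ and $\omega' \sim \alpha'$ are independent, and the $\pi_v$ are then chosen independently with probabilities proportional to $q_v$. By (\ref{EqW}),
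$$\cH_n(\alpha \otimes \alpha') = \cH_n(\alpha) + \cH_n(\alpha'),$$
and $\alpha \otimes \alpha'$ is Gibbs if $\alpha$ and $\alpha'$ are. Gibbs measures have two properties that we use repeatedly.
\begin{enumerate}
\item[(G1)] If $\cB$ is a null event, then almost surely no finite modification of the configuration lies in $\cB$. This holds in both models, since all weights are positive.
\item[(G2)] Reversing all loops that meet a given finite set of edges preserves the measure.
\end{enumerate}
For a measure $\lambda$ on double configurations, let $\tilde \lambda$ be the measure obtained by giving the infinite strands new, independent and uniform directions.

\begin{definition}
Let $\theta$ be a random variable with law $\sP$ and expectation $\sE$, where $\sP$ is invariant under an action of $\Z^d$. Let $\lambda^\theta$ be probability measures on ice configurations or on double configurations, with $\lambda^{\theta + z} = \lambda^\theta + z$. We call this family {\em optimal} if $\sE \, \cH_n(\lambda^\theta) = o(n^d)$.
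\end{definition}

If $\mu$ is a Gibbs measure and $\omega \sim \mu$, then $\alpha = \lim_n \PP^\omega_{\Lambda_n}$ exists almost surely. It is a tail trivial Gibbs measure, it is the conditional law of $\omega$ given the tail $\sigma$-algebra, and $\sE \, \alpha = \mu$; see \cite[Chapter 7]{Geo}. We call $\alpha$ the {\em tail component} of $\mu$. Its law is translation invariant and ergodic if $\mu$ is. Distinct tail trivial Gibbs measures are mutually singular.

The next three lemmas are proved in Section \ref{S32}. The first is the Lanford--Ruelle theorem \cite{LR} in a random environment, cf. \cite{BGMT}, and the other two adapt arguments from \cite{She, CSW}.

\begin{lemma}\label{LGibbs}
If $\lambda^\theta$ is optimal, then it is almost surely a Gibbs measure. In particular, equilibrium measures are Gibbs.
\end{lemma}

\begin{lemma}\label{LOpt}
The tail component of an equilibrium measure is optimal. If a family $\lambda^\theta$ of measures on double configurations is optimal, then so is $\tilde \lambda^\theta$.
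\end{lemma}

\begin{lemma}\label{LMid}
If $u$ and $u'$ are fluxes of ergodic equilibrium measures, then so is $(u + u')/2$.
\end{lemma}

We will also use the ergodic theorem along strands. Suppose $(\theta, \omega, \omega', \pi)$ has a translation invariant law, and $t_e$ is a bounded equivariant function of $\theta$ and $m$. Consider the product of this law with the counting measure on the zero edges in $E_0$. It is preserved by the invertible map that moves the marked edge one step along its strand and translates it back to $E_0$. Birkhoff's theorem then gives the following.
\begin{enumerate}
\item[(B)] Almost surely, on each strand the forward and backward Ces\`aro limits of $t_e \omega_e$ exist and are equal. If $\bar t_e$ denotes their value on the strand through $e$, then the sums of $t_e \omega_e$ and of $\bar t_e$ over the edges $e \in E_0$ on infinite strands have the same expectation.
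\end{enumerate}

\begin{definition}\label{DefPair}
Let $\mu, \mu'$ be ergodic equilibrium measures with fluxes in $\cN^\circ$. An {\em ergodic pair} for $\mu, \mu'$ is a coupling $\theta = (\alpha, \alpha')$ of their tail components, whose law $\sP$ is translation invariant and ergodic. We write $\lambda = \lambda^\theta = \alpha \otimes \alpha'$.
\end{definition}

We record some properties of ergodic pairs, valid for almost every $\theta$. By Lemmas \ref{LGibbs} and \ref{LOpt}, $\lambda$ and $\tilde \lambda$ are Gibbs. By Lemma \ref{LRobust}, the flows $\omega$, $\omega'$ and $m$ are $\lambda$-almost surely robust. The measure $\lambda$ is tail trivial, because $\PP^\omega_{\Lambda_n} \otimes \PP^{\omega'}_{\Lambda_n} \to \lambda$ almost surely. The number of infinite strands is unchanged by finite modifications, so it is $\lambda$-almost surely constant. By ergodicity this constant does not depend on $\theta$, and we denote it by $N \in \{0, 1, \dots, \infty\}$.

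Finally, if $\alpha$ and $\alpha'$ are independent tail components of $\mu$ and $\mu'$, then almost every ergodic component of their joint law is an ergodic pair, since the two marginals are ergodic.

\subsection{Proof of Lemmas \ref{LGibbs}, \ref{LOpt} and \ref{LMid}}\label{S32}

\begin{proof}[Proof of Lemma \ref{LGibbs}]
Fix a finite $\Lambda \subset \Lambda_k$, and choose at least $c_k n^d$ translates $\Lambda_k + z_j \subset \Lambda_n$ with disjoint sets $E(\Lambda_k + z_j)$. Let $X_j$ be the variables interior to $\Lambda + z_j$, and let $Y$ be all other variables of $\FF_n$. Let $Y_j$ be the part of $Y$ located on $\Lambda_k + z_j$ and $E(\Lambda_k + z_j)$. Under $\FF_n$ and given $Y$, the $X_j$ are independent, and the law $g_j$ of $X_j$ is the finite volume Gibbs distribution, which is determined by $Y_j$.

Write $D$ for relative entropy and $\mathcal{L}$ for conditional laws under $\lambda^\theta$. The chain rule, superadditivity with respect to product measures and convexity give
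$$\cH_n(\lambda^\theta) \geq \sum_j \int D\big(\mathcal{L}(X_j | Y) \, \| \, g_j\big) \, d\lambda^\theta \geq \sum_j \int D\big(\mathcal{L}(X_j | Y_j) \, \| \, g_j \big) \, d\lambda^\theta.$$
By translation invariance all terms on the right have the same $\sP$-expectation, which does not depend on $n$. By optimality it is zero. Letting $k \to \infty$ we obtain the Gibbs property for $\Lambda$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LOpt}]
The difference $\sE \, \cH_n(\alpha) - \cH_n(\mu)$ is the mutual information between the arrows on $E(\Lambda_n)$ and the tail $\sigma$-algebra. By the Gibbs property it is at most the entropy of the arrows on $\partial \Lambda_n$, which is $O(n^{d-1})$.

For the second claim, let $J$ be the set of edges of $\partial \Lambda_n$ whose strand has been reversed. Given $J$, the old and new configurations on $\Lambda_n$ determine each other. Hence their entropies differ by $O(n^{d-1})$, while their weights are equal.
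\end{proof}

\begin{proof}[Proof of Lemma \ref{LMid}]
Let $\mu, \mu'$ be the two measures, put $\lambda = \mu \otimes \mu'$ and sample from $\tilde \lambda$. By Lemma \ref{LOpt}, and since relative entropy decreases under projections, the law of $\omega$ is an equilibrium measure. By (E1) so is almost every one of its ergodic components. The flow $m$ has asymptotic flux $(u+u')/2$. So it suffices to show that $n^{-d} \sum_{e \in D_n} \omega_e \vec e \to 0$ in $L^1$, where $D_n$ is the set of zero edges with $e^- \in \Lambda_n$.

Replacing each term by its average over the next $k$ edges of its strand changes the sum by $O(kn^{d-1})$. By (B), as $k \to \infty$ these averages converge in $L^1$ to a velocity $v(\gamma)$ of the strand $\gamma$, and $v(\gamma) = 0$ for loops. We may thus replace the sum by $\sum_\gamma v(\gamma) |\gamma \cap D_n|$. Given the skeleton, these terms are independent and symmetric, so the second moment is at most the expectation of
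$$C \sum_{e \in D_n} \one\{v(\gamma_e) \neq 0\} \cdot |\gamma_e \cap D_n|,$$
where $\gamma_e$ is the strand through $e$. If $v(\gamma_e) \neq 0$, then $\gamma_e$ has only $O(n) = o(n^d)$ edges within distance $O(n)$ of $e$. By translation invariance and bounded convergence, the second moment is $o(n^{2d})$.
\end{proof}

\section{Rematching the ends of infinite strands}\label{S4}

This section treats ergodic pairs with no infinite strands or with at least two. We prove the following.

\begin{proposition}\label{PMany}
For an ergodic pair with $N \neq 1$ we have $\alpha = \alpha'$ almost surely.
\end{proposition}

\subsection{Strands have no intrinsic direction}\label{S41}
We rely on two deterministic lemmas, proved in Section \ref{S42}. The second will only be used in Section \ref{S5}.

\begin{lemma}\label{LEnds}
Let $\zeta = (m, \pi)$ be a skeleton with $m$ robust and with at least two infinite strands, and let $\beta$ be a real function on its ends. Suppose that in every finite modification of $\zeta$, the values of $\beta$ at the two ends of each infinite strand add up to zero. Then $\beta \equiv 0$.
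\end{lemma}

\begin{lemma}\label{LVisit}
Let $\zeta = (m, \pi)$ be a skeleton with $m$ robust and with an infinite strand. Every edge lies on an infinite strand of some finite modification of $\zeta$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{PMany}]
Let $t_e$ be a bounded equivariant function of $\theta$ and of the values of $m$ within a fixed distance of $e$. We claim that
\begin{equation}\label{EqNoBias}
\sE \int \sum_{e \in E_0} t_e (\omega_e - \omega'_e) \, d\lambda = 0.
\end{equation}
Only zero edges contribute, and those on loops contribute zero by (G2). So we may assume $N \geq 2$.

For an end, let $\beta$ be the Ces\`aro limit of $\pm t_e$ along it, where the sign is $+$ if the reference direction of $e$ points towards the end. For fixed $\theta$, this limit is unchanged by finite modifications. Let $\cB$ be the set of skeletons with an infinite strand on which the two limits fail to exist or to add up to zero. By (B), for almost every $\theta$ we have $\tilde \lambda(\cB) = \lambda(\cB) = 0$.

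Suppose that with positive probability the skeleton $\zeta$ has a finite modification $\zeta' \in \cB$. The two skeletons share all but finitely many strands. Their remaining infinite strands define two perfect matchings of the same finite set of ends. The union of two perfect matchings consists of even cycles, so we can label these ends as incoming or outgoing in such a way that both matchings join opposite labels. Given $\zeta$, its strands are directed according to these labels with positive $\tilde \lambda$-probability. When they are, the double configuration has a finite modification with skeleton $\zeta'$. As $\tilde \lambda$ is Gibbs, this contradicts (G1).

Therefore Lemma \ref{LEnds} applies almost surely and gives $\beta \equiv 0$. By (B) the infinite strands contribute zero to (\ref{EqNoBias}), which proves the claim.

Now fix an edge $e$, a finite set $F \subset E \setminus \{e\}$, a pattern $\sigma \in \{\pm 1\}^F$ and a bounded function $g$. Take $t_e = g(\theta) \one\{m|_F = \sigma\}$, extended equivariantly to the orbit of $e$ and by zero to other edges. The condition $m|_F = \sigma$ means that both $\omega$ and $\omega'$ equal $\sigma$ on $F$. Let $\sigma^\pm$ be the extensions of $\sigma$ by $\pm 1$ on $e$, and identify patterns with cylinder events. As $g$ is arbitrary, (\ref{EqNoBias}) gives
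$$\alpha(\sigma^+) \, \alpha'(\sigma^-) = \alpha(\sigma^-) \, \alpha'(\sigma^+) \quad \mbox{almost surely.}$$
If $\alpha(\sigma) = \alpha'(\sigma)$, this implies $\alpha(\sigma^\pm) = \alpha'(\sigma^\pm)$. By induction on $|F|$ we conclude that $\alpha = \alpha'$.
\end{proof}

\subsection{Proof of Lemmas \ref{LEnds} and \ref{LVisit}}\label{S42}
We will use functions $\Phi : E \to \{0, \pm 1\}$ which, outside a finite set of edges, consist of unit currents along finitely many ends. We call these {\em currents}. The {\em outflow} of $\Phi$ through an end is $1$, $-1$ or $0$, and the sum of all outflows equals $\sum_v \dv \Phi(v)$.

\begin{lemma}\label{LRoute}
Let $\zeta = (m, \pi)$ be a skeleton with $m$ robust, let $\gamma$ be a strand, and suppose there is an infinite strand other than $\gamma$. Then there are a vertex $w$ of $\gamma$, an infinite strand $\gamma' \neq \gamma$, a finite modification $\zeta' = (m', \pi')$ and a current $\Phi$ supported on the zero edges of $m'$, with the following properties.
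\begin{enumerate}
\item[(i)] If $\gamma$ is infinite, then $\dv \Phi = 4 \cdot \one_w$. If $\gamma$ is a loop, then $\dv \Phi = 2 \cdot \one_w$ and $m' = 0$ on $\gamma$.
\item[(ii)] The total outflow of $\Phi$ through the two ends of an infinite strand of $\zeta$ is $2$ if this strand is $\gamma$ or $\gamma'$, and is $0$ otherwise.
\end{enumerate}
\end{lemma}
\begin{proof}
We construct two augmenting paths, one from $\gamma$ to $\gamma'$ and one back.

{\bf Step 1.} Allow two kinds of moves: along a non-zero edge in the direction of $m$, and between any two vertices of a loop other than $\gamma$. Let $R$ be the set of vertices reachable from the vertices of $\gamma$. If $R$ met no infinite strand other than $\gamma$, then $m$ would point into $R$ on every edge of $\partial R$. By robustness $\partial R$ would be finite, and by (I1) it would be empty. Then $R = V$, which is a contradiction.

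Take a shortest sequence of moves from a vertex $w$ of $\gamma$ to a vertex $v$ of an infinite strand $\gamma' \neq \gamma$. It uses each edge and each loop at most once. Realizing each move of the second kind by an arc of its loop, we obtain a trail from $w$ to $v$. Let $P$ be the unit current along it. Let $\hat P$ be $P$ minus the unit currents around the loops that were used, each taken in the direction of its arc. In other words, $\hat P$ uses the complementary arcs, and $\dv \hat P = \dv P = \one_w - \one_v$.

Let $\Gamma'$ be the current that leaves $v$ along both halves of $\gamma'$. Define $\Gamma$ in the same way from $w$ and $\gamma$ if $\gamma$ is infinite, and put $\Gamma = 0$ otherwise. Set
$$m_1 = m - P, \qquad \Phi_1 = \Gamma + \hat P + \Gamma'.$$
Call a strand of $\zeta$ {\em free} if it is not $\gamma$, $\gamma'$ or a loop used by $P$. The function $m_1$ takes values in $\{0, \pm 1\}$. Its set of zero edges is the disjoint union of the support of $\Phi_1$, the free strands and, if $\gamma$ is a loop, $\gamma$. If $v = w$ we take $\zeta' = \zeta$ and $\Phi = \Phi_1$, so assume $v \neq w$. Then $\dv m_1 = \one_v - \one_w$, while $\dv \Phi_1$ equals $1$ at $v$ and vanishes outside $\{v,w\}$.

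{\bf Step 2.} Now allow moves along an edge in the direction of $m_1$ or of $\Phi_1$, and between any two vertices of a free strand. Let $R$ be the set reachable from $v$. We claim that $w \in R$.

Neither $m_1$ nor $\Phi_1$ points out of $R$ on any edge, and free strands do not meet $\partial R$. The support of $\Phi_1$ consists of a finite set and at most four directed rays, each of which enters $R$ at most once. Hence $m$ points into $R$ on all but finitely many edges of $\partial R$. By robustness and (I1), either $R$ or its complement is finite. Suppose $w \notin R$. If $R$ is finite, then $\sum_{x \in R} \dv \Phi_1(x) = 1$, so $\Phi_1$ points out of $R$ somewhere. If $V \setminus R$ is finite, then $\sum_{x \notin R} \dv m_1(x) = -1$, so $m_1$ points out of $R$ somewhere. Both are impossible, and the claim follows.

Take a shortest sequence of moves from $v$ to $w$. It uses each edge and each free strand at most once. As before, we realize it by a trail with unit current $Q$, and let $\hat Q$ be $Q$ minus the unit currents along the entire free strands that were used. Set
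$$m' = m_1 - Q, \qquad \Phi = \Phi_1 - \hat Q.$$
Where $Q$ follows $m_1$ we have $m' = 0$ and $|\Phi| = 1$. Where $Q$ follows $\Phi_1$ or a free strand we have $|m'| = 1$ and $\Phi = 0$. On the rest of a used free strand we have $m' = 0$ and $|\Phi| = 1$. Nothing else has changed. Thus $m'$ is a flow with values in $\{0, \pm 1\}$, $\Phi$ is supported on its zero edges, and (i) holds. Each infinite free strand that was used has outflows $1$ and $-1$, which gives (ii). We choose $\pi'$ arbitrarily at the vertices where $m$ has changed, and keep $\pi$ elsewhere.
\end{proof}

If a loop shares a vertex with an infinite strand, then changing the pairing at that vertex {\em splices} the loop into the strand, without affecting its ends. By a {\em component} of a skeleton we mean a connected component of the graph formed by its zero edges.

\begin{proof}[Proof of Lemma \ref{LEnds}]
We first show that if a component of a finite modification of $\zeta$ contains at least two infinite strands, then $\beta$ vanishes on their ends. Take an infinite strand in this component. It is joined to another one by a finite chain of loops, with consecutive strands sharing a vertex. After splicing these loops into the first strand, the two infinite strands share a vertex. The three ways to pair their four edges there produce all three matchings of their four ends. So any two of the four values of $\beta$ add up to zero, and all of them vanish.

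Suppose now that $\beta \neq 0$ on the ends of a strand $\gamma$ of $\zeta$, and apply Lemma \ref{LRoute}. Let $\mathcal{E}$ be the set of ends with $\beta \neq 0$. Each infinite strand of $\zeta$ has both or none of its ends in $\mathcal{E}$, so by (ii) the total outflow of $\Phi$ through $\mathcal{E}$ is at least $2$.

On the other hand, by the first paragraph $\mathcal{E}$ splits into pairs, each consisting of the ends of the only infinite strand in some component $K$ of $\zeta'$. Restricting $\Phi$ to $K$, we see that the outflow through such a pair is $4$ if $w \in K$, and $0$ otherwise. It cannot exceed $2$, so it is $0$. The total outflow through $\mathcal{E}$ is therefore $0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LVisit}]
Let $e$ be the edge, and suppose first that $m_e \neq 0$. Let $R$ be the set reachable from the head of this arrow, by following $m$ on non-zero edges and moving freely on zero edges. As in Step 1 above, $R = V$. Hence $e$ lies on a simple cycle that never opposes $m$. Subtracting the unit current around it, we reduce to the case $m_e = 0$.

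If $e$ lies on a loop $\gamma$, apply Lemma \ref{LRoute}. The component of $w$ in $\zeta'$ contains $\gamma$. It also contains an infinite strand, since $\Phi$ has non-zero total divergence on it. Splicing a chain of loops puts $e$ on an infinite strand.
\end{proof}

\section{The case of one infinite strand}\label{S5}

Throughout this section we fix an ergodic pair with $N = 1$, and our goal is the following.

\begin{proposition}\label{POne}
For an ergodic pair with $N = 1$ we have $\alpha = \alpha'$ almost surely.
\end{proposition}

\subsection{Comparison of four configurations}\label{S51}
Put $\bar \lambda = \sE \, \lambda$, and let $\gamma$ be the infinite strand, directed by $\omega$. For edges $x,y$ we write $x \prec y$ if both lie on $\gamma$ and $x$ comes first. For sets of edges, $T \prec T' \prec T''$ means that every edge of $\gamma$ in one of these sets precedes every edge of $\gamma$ in each later set. When $x, y \in \gamma$, we let $\hat \omega$ and $\hat \omega'$ be the result of reversing $\omega$ and $\omega'$ on the part of $\gamma$ between the midpoints of $x$ and $y$.

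Let $\theta_* = (\alpha_*, \alpha'_*)$ be an independent copy of $\theta$, and put $\lambda_* = \alpha_* \otimes \alpha'_*$. We need three lemmas, whose proofs are given in Section \ref{S52}.

\begin{lemma}\label{LSwitch}
Almost surely, for all distinct edges $x,y$, finite $F \subset E \setminus \{x,y\}$ and $\sigma \in \{\pm 1\}^F$,
$$\lambda \big(x \prec y, \ \hat \omega|_F = \sigma \big) \cdot \lambda_* \big(y \prec x, \ \hat \omega|_F = \sigma \big) \leq \alpha(\sigma) \, \alpha_*(\sigma).$$
\end{lemma}

\begin{lemma}\label{LMix}
For every event $\cB$ there are functions $\delta_r(\theta)$, with $\sE \, \delta_r \to 0$ as $r \to \infty$, such that for all events $\cA$
$$\frac{1}{(2r+1)^d} \sum_{\|z\|_\infty \leq r} \big| \lambda(\cA \cap (\cB + z)) - \lambda(\cA) \lambda(\cB + z) \big| \leq \delta_r(\theta).$$
Moreover, $\bar \lambda$ is ergodic.
\end{lemma}

\begin{lemma}\label{LOrder}
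For every finite $T \subset E$ there are $z_1, z_2 \in \Z^d$, such that the sets $T$, $T_1 = T + z_1$ and $T_2 = T + z_2$ are disjoint, and
$$\bar \lambda(T_1 \prec T \prec T_2) \geq 1/5, \qquad \bar \lambda(T_2 \prec T_1 \prec T) \geq 1/5.$$
\end{lemma}

\begin{proof}[Proof of Proposition \ref{POne}]
Fix $e \in E_0$. As there are only two ends, every finite modification of the skeleton is the skeleton of a finite modification of the double configuration. By Lemma \ref{LVisit} and (G1) we therefore have $\lambda(e \in \gamma) > 0$ almost surely. Choose $\epsilon > 0$ with $\sP(\lambda(e \in \gamma) < \epsilon) \leq 10^{-3}$.

Fix a finite $F \subset E$, and let $r$ be so large that $F \subset E(\Lambda_r)$. Apply Lemma \ref{LOrder} to $T = E(\Lambda_{2r})$, and call its two events $\cA_1$ and $\cA_2$. Let $z, z', z''$ be independent and uniform in $\Z^d \cap [-r,r]^d$, and put
$$x = e + z_1 + z' \in T_1, \qquad y = e + z_2 + z'' \in T_2.$$
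For $\sigma \in \{\pm 1\}^F$ let $\sigma_z$ be the translated pattern on $F + z \subset T$.

On $\cA_1 \cap \{x,y \in \gamma\}$ we have $x \prec y$, and the reversed part of $\gamma$ contains all edges of $\gamma$ in $T$. So on $T$ the configuration $\hat \omega$ differs from $\omega'$ exactly on the loops. By (G2), $\hat \omega|_T$ and $\omega'|_T$ have the same law on this event. On $\cA_2 \cap \{x,y \in \gamma\}$ we have $y \prec x$ and $\hat \omega|_T = \omega|_T$. Lemma \ref{LSwitch} now gives
\begin{equation}\label{EqFour}
\lambda \big(\cA_1, \ x,y \in \gamma, \ \omega'|_{F+z} = \sigma_z \big) \cdot \lambda_* \big(\cA_2, \ x,y \in \gamma, \ \omega|_{F+z} = \sigma_z \big) \leq \alpha(\sigma_z) \, \alpha_*(\sigma_z).
\end{equation}
We apply Lemma \ref{LMix} three times to each factor on the left, averaging in turn over $z$, $z'$ and $z''$. As $\sP$ is translation invariant, the bounds on the expected errors do not depend on $z_1$ and $z_2$. Thus
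\begin{equation}\label{EqFour2}
M \cdot \alpha'(\sigma_z) \, \alpha_*(\sigma_z) \leq \alpha(\sigma_z) \, \alpha_*(\sigma_z) + \Delta_r \quad \mbox{for all } \sigma \in \{\pm 1\}^F,
\end{equation}
where $\Delta_r \to 0$ in probability as $r \to \infty$, and
$$M = \lambda(\cA_1) \, \lambda_*(\cA_2) \, \lambda(x \in \gamma) \, \lambda(y \in \gamma) \, \lambda_*(x \in \gamma) \, \lambda_*(y \in \gamma).$$

The first two factors of $M$ are independent, and each is at least $1/10$ with probability at least $1/10$. Hence $M \geq c := \epsilon^4/100$ with probability at least $10^{-2} - 4 \cdot 10^{-3} > 1/200$. Notice that $c$ does not depend on $F$. The joint law of the numbers $\alpha(\sigma_z), \alpha'(\sigma_z), \alpha_*(\sigma_z)$ is the same as for $z = 0$. Letting $r \to \infty$ in (\ref{EqFour2}), we conclude that with probability at least $1/200$
$$c \, \alpha'(\sigma) \, \alpha_*(\sigma) \leq \alpha(\sigma) \, \alpha_*(\sigma) \quad \mbox{for all } \sigma \in \{\pm 1\}^F.$$
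If $\alpha'(\sigma) > 0$, then $\sigma$ extends to an ice configuration, and $\alpha_*(\sigma) > 0$ by Lemma \ref{LSupport} and (G1). So we may cancel $\alpha_*(\sigma)$. Letting $F$ increase to $E$, we see that $c \alpha' \leq \alpha$ with probability at least $1/200$. On this event $\alpha$ and $\alpha'$ are not mutually singular, so they are equal. The event $\{\alpha = \alpha'\}$ is translation invariant, and by ergodicity it has probability one.
\end{proof}

\subsection{Proof of Lemmas \ref{LSwitch}, \ref{LMix} and \ref{LOrder}}\label{S52}

\begin{proof}[Proof of Lemma \ref{LSwitch}]
Let $\Omega^{xy}$ be the set of arrow configurations that satisfy the ice rule at every vertex, in which the two halves of $x$ point towards its midpoint and the two halves of $y$ point away from its midpoint. The vertex weights make sense for these. Let $\Lambda$ be a finite set to which $x$, $y$ and the edges of $F$ are interior. For $\xi \in \Omega$ define
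$$g^{xy}_\sigma(\xi) = \frac{1}{Z_\Lambda^\xi} \sum_{\eta} W_\Lambda(\eta),$$
where the sum is over $\eta \in \Omega^{xy}$ that equal $\sigma$ on $F$ and agree with $\xi$ on the edges not interior to $\Lambda$. We omit $\sigma$ from the notation when there is no constraint on $F$, and write $\nu[g] = \int g \, d\nu$.

{\bf Step 1.} If $x \prec y$, then $\hat \omega \in \Omega^{xy}$ and $\hat \omega' \in \Omega^{yx}$. The reversal preserves the skeleton, and hence the weight. It is injective, since the skeleton determines the reversed part. Let $\cA_\Lambda$ be the event that all vertices of this part lie in $\Lambda$. Condition on the variables not interior to $\Lambda$, and sum over the pairings in $\Lambda$ using (\ref{EqW}). We get
$$\lambda(\cA_\Lambda, \ x \prec y, \ \hat \omega|_F = \sigma) \leq \alpha[g^{xy}_\sigma] \, \alpha'[g^{yx}], \qquad \lambda_*(\cA_\Lambda, \ y \prec x, \ \hat \omega|_F = \sigma) \leq \alpha_*[g^{yx}_\sigma] \, \alpha'_*[g^{xy}].$$
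Since $\Lambda$ can be taken arbitrarily large, it suffices to prove that almost surely
\begin{equation}\label{EqSwitch}
\alpha[g^{xy}_\sigma] \, \alpha_*[g^{yx}_\sigma] \leq \alpha(\sigma) \, \alpha_*(\sigma) \qquad \mbox{and} \qquad \alpha'_*[g^{xy}] \, \alpha'[g^{yx}] \leq 1.
\end{equation}
We prove the first inequality; the second is the same statement for $\mu'$, with $F$ empty. The measures $\alpha$ and $\alpha_*$ are independent tail components of $\mu$. Apply Proposition \ref{PMany} to the ergodic components of their joint law. It shows that almost surely, either $\alpha = \alpha_*$, or $\alpha \otimes \alpha_*$ is supported on double configurations with exactly one infinite strand.

{\bf Step 2.} By a {\em broken configuration} we mean an element of $\Omega^{xy} \times \Omega^{yx}$, together with a pairing at each vertex as in (\ref{EqW}). Its two arrow configurations disagree on all four halves of $x$ and $y$. So it has an ordinary skeleton, in which $x$ and $y$ are zero edges. Along each strand the direction is constant, except that it changes at the midpoints of $x$ and $y$.

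Suppose $x$ and $y$ lie on the same strand. We then select a finite arc of this strand between their midpoints, by a rule that depends only on the skeleton. Reversing this arc gives a double configuration with the same skeleton, and this map is injective.

For a double configuration $(\xi, \xi', \pi)$ put $G = g^{xy}_\sigma(\xi) g^{yx}_\sigma(\xi')$. By (\ref{EqW}), $Z^\xi_\Lambda Z^{\xi'}_\Lambda G$ is the total weight in $\Lambda$ of the broken configurations with $m|_F = \sigma$ that agree with $(\xi, \xi', \pi)$ on the variables not interior to $\Lambda$. For a finite $K \supset \Lambda$, let $G_K \leq G$ be the contribution of those in which $x$ and $y$ lie on the same strand, and all vertices of the selected arc lie in $K$. We claim that for every double configuration $\eta$
\begin{equation}\label{EqSwitch2}
\PP_K^\eta[G_K] \leq \PP_K^\eta(m|_F = \sigma).
\end{equation}
Indeed, summing first over the variables interior to $\Lambda$ cancels the factor $Z^\xi_\Lambda Z^{\xi'}_\Lambda$. Hence $Z_K^\eta \cdot \PP_K^\eta[G_K]$ is a sum of weights in $K$ of distinct broken configurations, each with boundary condition $\eta$, with $m|_F = \sigma$ and with its arc in $K$. Reversing the arc maps them injectively to double configurations with the same weight, boundary condition and $m$. This proves (\ref{EqSwitch2}).

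{\bf Step 3.} Suppose that $\alpha \otimes \alpha_*$ has exactly one infinite strand. A broken configuration counted by $G$ then has one incoming and one outgoing end. So the direction changes an even number of times along its infinite strand, and the same holds for every loop. Therefore $x$ and $y$ lie on the same strand, and $G_K$ increases to $G$ as $K$ increases to $V$. Integrating (\ref{EqSwitch2}) against the Gibbs measure $\alpha \otimes \alpha_*$ gives (\ref{EqSwitch}).

Suppose instead that $\alpha = \alpha_*$. Apply (\ref{EqSwitch2}) with $K = \Lambda_n$, to the double configuration $\eta$ formed by two copies of $\xi \in \Omega$. Now all strands are loops in $K$, so $G_K = G$ and
$$\PP_{\Lambda_n}^\xi[g^{xy}_\sigma] \cdot \PP_{\Lambda_n}^\xi[g^{yx}_\sigma] \leq \PP_{\Lambda_n}^\xi(\sigma)^2.$$
The functions involved depend on finitely many arrows, and $\PP^\xi_{\Lambda_n} \to \alpha$ for $\alpha$-almost every $\xi$. Letting $n \to \infty$ we again obtain (\ref{EqSwitch}).
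\end{proof}

\begin{proof}[Proof of Lemma \ref{LMix}]
The left side is the covariance under $\lambda$ of $\one_{\cA}$ with an average of the functions $\pm \one_{\cB + z}$, for suitable signs. By the Cauchy--Schwarz inequality we may take
$$\delta_r^2 = \frac{1}{(2r+1)^{2d}} \sum_{\|z\|_\infty, \|z'\|_\infty \leq r} \big| \operatorname{Cov}_\lambda(\one_{\cB + z}, \one_{\cB + z'}) \big|.$$
By translation invariance, it remains to show that $\sE \, |\operatorname{Cov}_\lambda(\one_{\cB}, \one_{\cB + z})| \to 0$ as $z \to \infty$. For events depending on finitely many variables this follows from the tail triviality of $\lambda$. The general case follows by approximating $\one_{\cB}$ in $L^1(\bar \lambda)$.

If $\cB$ is translation invariant, taking $\cA = \cB$ shows that $\lambda(\cB) \in \{0,1\}$ almost surely. This value is an invariant function of $\theta$ and so is constant. Hence $\bar \lambda$ is ergodic.
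\end{proof}

\begin{proof}[Proof of Lemma \ref{LOrder}]
All probabilities refer to $\bar \lambda$. Number the edges of $\gamma$ consecutively by integers. Let $I(z)$ be the number of the edge $e \in \gamma$ for which $p(e^-)$ is closest to $z$, with ties broken in a translation invariant way. The function $I$ is defined up to an additive constant, and its increments are stationary. The strand takes bounded steps, so
\begin{equation}\label{EqFar}
|I(z) - I(0)| \to \infty \quad \mbox{in probability as } z \to \infty.
\end{equation}
Let $\mathcal{C}_z = \{I(0) < I(z)\}$ and $f(z) = \bar \lambda(\mathcal{C}_z)$. For fixed $a \in \Z^d$, the law of $I(z + a) - I(z)$ does not depend on $z$. Together with (\ref{EqFar}), this shows that for fixed $a, a' \in \Z^d$
\begin{equation}\label{EqSlow}
\bar \lambda \big( \mathcal{C}_z \, \triangle \, \{I(a) < I(z + a')\} \big) \to 0 \quad \mbox{as } z \to \infty.
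\end{equation}
In particular, the increments of $f$ between neighboring points tend to zero at infinity. By translation invariance and (\ref{EqFar}) we also have $f(z) + f(-z) \to 1$. Since $d \geq 2$, the points $z$ and $-z$ are joined by a lattice path that stays far from the origin. Hence there is a sequence $z^k \to \infty$ with $f(z^k) \to 1/2$.

By (\ref{EqSlow}) with $a = a'$, every weak limit point of $\one_{\mathcal{C}_{z^k}}$ in $L^2(\bar \lambda)$ is translation invariant. By Lemma \ref{LMix} it is the constant $1/2$. Using (\ref{EqFar}) and (\ref{EqSlow}) once more, we conclude that for fixed $z_1$ both
$$\bar \lambda \big( I(z_1) < I(0) < I(z^k) \big) \qquad \mbox{and} \qquad \bar \lambda \big( I(z^k) < I(z_1) < I(0) \big)$$
converge to $f(-z_1)/2$ as $k \to \infty$.

The numbers of the edges of $\gamma$ in $T + z$ differ from $I(z)$ by at most a finite random variable, whose law does not depend on $z$. By (\ref{EqFar}), if three points are far apart, then the corresponding translates of $T$ are ordered according to $I$ with probability close to one. We may therefore take $z_1 = -z^j$ with $j$ large, and then $z_2 = z^k$ with $k$ large depending on $j$.
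\end{proof}

\section{Proof of Theorems \ref{T1} and \ref{T2}}\label{S6}

Fix $u \in \cN^\circ$. The proof has four steps. We first add a field so that $u$ maximizes the entropy. Next we combine Propositions \ref{PMany} and \ref{POne} to show that there is only one equilibrium measure. In the third step we use patching to estimate partition functions with boundary conditions of flux $u$. In the last step this estimate identifies all ergodic Gibbs measures of flux $u$ with the equilibrium measure, and yields Theorem \ref{T2}.

\medskip
\noindent{\bf Step 1.} As $s$ is concave and $u \in \cN^\circ$, there is $h \in \R^d$ such that $u' \mapsto s(u') + h \cdot u'$ is maximal at $u$. Multiply each $w_v(\sigma)$ by $\exp(\sum_{e^- = v} \sigma_e \, h \cdot \vec e)$. The new weights are strictly windable, and the entropy of a measure of flux $u'$ increases by $h \cdot u'$. The measures $\PP^\xi_\Lambda$ do not change, because $\sum_e (\omega_e - \xi_e) \vec e = \langle \omega - \xi, \nabla p \rangle = 0$ when $\omega$ is a finite modification of $\xi$. From now on we may assume that $u$ belongs to the convex set $\mathcal{M}$ of maximizers of $s$ on $\cN$.

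\medskip
\noindent{\bf Step 2.} Let $\mu, \mu'$ be ergodic equilibrium measures with fluxes in $\cN^\circ$, and let $\alpha, \alpha'$ be independent tail components of them. Applying Propositions \ref{PMany} and \ref{POne} to the ergodic components of the law of $(\alpha, \alpha')$, we get $\alpha = \alpha'$ almost surely. By independence both are deterministic. Thus $\mu = \mu'$, and this measure is tail trivial.

By (E1), $\mathcal{M}$ is the closed convex hull of the fluxes of ergodic equilibrium measures. By Lemma \ref{LMid} these fluxes are dense in $\mathcal{M}$. If $\mathcal{M}$ had a point other than $u$, two distinct such fluxes would lie in $\cN^\circ$, which we have just excluded. Hence $\mathcal{M} = \{u\}$, and there is exactly one equilibrium measure $\mu_u$. It is ergodic, tail trivial and Gibbs, and it is the only translation invariant measure of flux $u$ and entropy $s(u)$.

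If $s$ were affine on a non-trivial segment with midpoint $u$, this segment would lie in $\mathcal{M}$. Since $u \in \cN^\circ$ was arbitrary, $s$ is strictly concave on $\cN^\circ$.

\medskip
\noindent{\bf Step 3.} We show that if $\xi^n \in \Omega$ has asymptotic flux $u$, then
\begin{equation}\label{EqZ}
\cH_n\big(\PP^{\xi^n}_{\Lambda_n}\big) = \log Z_n - \log Z_{\Lambda_n}^{\xi^n} = o(n^d).
\end{equation}
The first equality holds because $\PP^{\xi^n}_{\Lambda_n}$ restricts to $\FF_n$ conditioned on the arrows on $\partial \Lambda_n$. By Egorov's theorem there is $\Omega' \subset \Omega$ with $\mu_u(\Omega') \geq 1/2$, such that every sequence $\eta^n \in \Omega'$ has asymptotic flux $u$. Fix $\delta \in (0,1)$ and put $k = \lfloor (1-\delta)n \rfloor$. Let $\Omega'_k$ be the set of restrictions of elements of $\Omega'$ to $E(\Lambda_k)$. The entropy inequality $\mu_u(\Omega'_k) \log (1/\FF_k(\Omega'_k)) \leq \cH_k(\mu_u) + \log 2$ and (E1) give $\FF_k(\Omega'_k) = e^{-o(n^d)}$.

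Lemma \ref{LPatch} applies to every sequence in $\Omega'$. So for all large $n$, each element of $\Omega'_k$ extends to a configuration counted by $Z_{\Lambda_n}^{\xi^n}$. The weights are bounded above and below by positive constants, and therefore
$$Z_{\Lambda_n}^{\xi^n} \geq e^{-C\delta n^d} \, Z_k \, \FF_k(\Omega'_k) \geq e^{-C' \delta n^d} \, Z_n$$
for all large $n$, where $C$ and $C'$ do not depend on $\delta$. This proves (\ref{EqZ}).

\medskip
\noindent{\bf Step 4.} Let $\mu$ be any ergodic Gibbs measure of flux $u$. By convexity of relative entropy, $\cH_n(\mu) \leq \int \cH_n(\PP^\xi_{\Lambda_n}) \, \mu(d\xi)$. The integrand is $O(n^d)$ uniformly in $\xi$, and by (\ref{EqZ}) it is $o(n^d)$ for almost every $\xi$. By (E1), $\mu$ is an equilibrium measure, so $\mu = \mu_u$. This completes the proof of Theorem \ref{T1}.

Finally, suppose that Theorem \ref{T2} fails for some $f$ and $\epsilon$. After possibly replacing $f$ by $-f$, the event that the average of $f$ exceeds $\int f \, d\mu_u + \epsilon$ has probability $e^{-o(n^d)}$ along a subsequence. Let $\nu_n$ be $\PP^{\xi^n}_{\Lambda_n}$ conditioned on this event. By (\ref{EqZ}) we have $\cH_n(\nu_n) = o(n^d)$ along the subsequence. Then (E2) produces an equilibrium measure $\nu$ with $\int f \, d\nu \geq \int f \, d\mu_u + \epsilon$, contradicting Step 2. \qed

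\end{document}
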